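# Signature Sequences and the Rationality of Real Intersections of Two Quadrics in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a smooth intersection $X$ of two real quadrics, of dimension $d$, is rational over $\mathbb R$. The answer was known for $d\le 4$. For every odd $d\ge5$ we prove that a very general $X$ is stably rational if and only if it is rational, and that this happens exactly when it contains a real line. For every power of two $d\ge2$ we prove that $X$ is rational if and only if its real locus is nonempty and connected. This extends theorems of Comessatti ($d=2$) and of Hassett, Kollár and Tschinkel ($d=4$). We also show that the powers of two are the only dimensions in which this connectedness criterion holds over every real closed field. All three results come from the signature sequence of the pencil of quadrics through $X$.

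## 1 Introduction

A smooth intersection of two complex quadrics of dimension at least two always has a birational parameterization. Over $\mathbb R$ there is a classical necessary condition for this, that the real locus be nonempty and connected. There is also a classical sufficient condition, that the variety contain a real line. The rationality problem concerns the varieties that satisfy the first condition and fail the second. It has been open in every dimension $d\ge5$.

Let $R$ be a real closed field, let $d\ge2$ and $N=d+3$, and let $A,B$ be quadratic forms in $N$ variables over $R$. Put

$$X=\{A=B=0\}\subset\mathbb P^{d+2}_R,\qquad f(\lambda)=\det(\lambda A-B).$$

We assume that $X$ is smooth of dimension $d$. Equivalently, $A$ can be chosen nonsingular and $f$ has $N$ distinct roots [Re]. Rationality always means rationality over $R$, and $X$ is *stably rational* if some $X\times\mathbb P^m$ is rational.

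When $R=\mathbb R$ and $d$ is odd, we call $X$ *general* if the Jacobian of the complex curve $y^2=f(\lambda)$ has endomorphism ring $\mathbb Z$. This holds for all $(A,B)$ outside a countable union of proper algebraic subsets, and for explicit pairs over $\mathbb Q$ (Section 5).

We prove three results.

1. For odd $d\ge5$, a general real $X$ without a real line is not stably rational (Theorem 3). This settles both rationality and stable rationality for very general $X$ in all these dimensions.
2. If $d$ is a power of two, every $X$ with nonempty connected real locus is rational (Theorem 4).
3. In every other dimension, statement 2 fails over the field of real Puiseux series, even for stable rationality (Theorem 5).

Our starting point is the method of Tu, Wang, Mourrain and Wang [TWMW] for intersection curves of quadric surfaces. They follow the index of $\lambda A-B$ across the real roots of $f$, and read the geometry from the jumps and the canonical form of the pair. In our problem the undecided sequences are monotone or have a single downward jump. In odd dimension, such a sequence forces a link between the hyperplane class and the middle cohomology, and the link rules out a decomposition of the diagonal. In even dimension, the index function can be rounded without changing the birational type, and rounding can remove the downward jump.

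Section 2 lists the sequences. Sections 3 and 4 treat odd and even dimensions. Section 5 explains how to apply the classification, and Section 6 summarizes it and says what remains open. The proof of Theorem 5 is in the appendix.

### 1.1 Related work

Krasnov [Kr] classified smooth real intersections of two quadrics up to isotopy by the signatures in the pencil. For $d=2$, rationality is equivalent to a nonempty connected real locus, by Comessatti [Co]. For $d=3$ it is equivalent to the existence of a line, by Hassett and Tschinkel [HT] and Benoist and Wittenberg [BW2]. Their obstruction uses torsors under the intermediate Jacobian and is specific to threefolds.

Hassett, Kollár and Tschinkel [HKT] proved the connectedness criterion for $d=4$, and rationality for some isotopy classes in higher even dimensions. In Theorem 4 we claim no novelty for type S, for odd $p$, or for $p=q$. The first case beyond these is type $(2,6)$ in dimension 8. Ji and Suzuki [JS] studied the same questions for the varieties of linear subspaces of $X$.

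Colliot-Thélène, Pirutka and Scavia [CPS] found stably irrational $X$ with connected real locus for $d=3$ and $d=7$, over the field of real Puiseux series. They asked for such examples over $\mathbb R$. To our knowledge, no $X$ over $\mathbb R$ with $d\ge5$ and nonempty connected real locus was even known to be irrational. Tschinkel and Zhang [TZ] found threefolds that are stably rational but not rational, so a genericity hypothesis in Theorem 3 is natural.

Several tools are borrowed. Combining a decomposition of the diagonal with the absence of Hodge endomorphisms, and factoring the intersection form through smaller varieties, are ideas of Voisin [V2]. For equivariant cycle classes we follow [BW1]. The substitution in Proposition 6 is a standard device in the birational geometry of quadrics [AO, To]. Theorem 5 follows the strategy of [CPS], with the specialization method of [V1, CP] in Schreieder's form [Sc].

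## 2 Preliminaries

### 2.1 Simultaneous block diagonalization

We need the canonical form of a pair only for simple roots. It is classical over $\mathbb R$ [Uh], and it holds over $R$ by Tarski's principle.

**Theorem 1.** *The pencil $\lambda A-B$ is congruent over $R$ to a direct sum of one block $\epsilon_i(\lambda-\lambda_i)$, with $\epsilon_i=\pm1$, for each root $\lambda_i\in R$, and one block $\begin{pmatrix}b&\lambda-a\\ \lambda-a&-b\end{pmatrix}$ for each pair of nonreal roots $a\pm b\sqrt{-1}$.*

### 2.2 Index sequences

The *index* of a form over $R$ is its number of positive eigenvalues. Following [TWMW], the *index sequence* $\langle s_0|s_1|\cdots|s_r\rangle$ lists the indices of $\lambda A-B$ on the successive intervals cut out by the real roots of $f$. We have $s_0+s_r=N$, and the jump at $\lambda_i$ is $\epsilon_i$. The *signature sequence* also records the signatures at the roots. For simple roots the two sequences determine each other.

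The *height* of $X$ is $\min_i\min(s_i,N-s_i)$, the least index of a nonsingular form in the span of $A$ and $B$. In height 0 some member is definite, so $X(R)$ is empty.

**Proposition 1.** *Suppose that $X$ has height 1, and choose $A$ of index $N-1$. Then one of the following holds.*

- ***Type S.*** *There is exactly one pair of nonreal roots, the sequence is $\langle1|2|\cdots|N-1\rangle$, and $X(R)\cong S^d$.*
- ***Type $(p,q)$***, *where $p,q\ge0$ and $p+q=d$. All roots are real, the sequence is $\langle 1|\cdots|p+2\,|\,p+1\,|\,p+2|\cdots|N-1\rangle$, and $X(R)\cong S^p\times S^q$.*

**Proof.** The index rises from 1 to $N-1$ in at most $N$ jumps of size one. So there are either $N-2$ jumps, all upward, or $N$ jumps, exactly one of them downward. The downward jump is neither first nor last, since the values 0 and $N$ do not occur.

In the first case, replacing $B$ by $(B-aA)/b$ gives

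$$A=\sum_{i=0}^dx_i^2+2uv,\qquad B=\sum_{i=0}^da_ix_i^2+v^2-u^2.$$

The real equations amount to $(v+u\sqrt{-1})^2=-\sum(a_i+\sqrt{-1})x_i^2$. For $x\ne0$ the right side lies in the lower half-plane, where it has a continuous square root. Each point of $X(R)$ has exactly one representative that uses this root and has $|x|=1$. Hence $X(R)\cong S^d$.

In the second case

$$\lambda A-B=\sum_{i=0}^p(\lambda-a_i)x_i^2-(\lambda-c)w^2+\sum_{j=0}^q(\lambda-b_j)y_j^2,\qquad a_i<c<b_j. \tag{1}$$

Real points have $w\ne0$. For $w=1$ the equations read $|x|^2+|y|^2=1$ and $\sum(c-a_i)x_i^2=\sum(b_j-c)y_j^2$. The map $(x,y)\mapsto(x/|x|,y/|y|)$ is then a homeomorphism onto $S^p\times S^q$. ∎

Replacing $B$ by $-B$ exchanges $p$ and $q$, so we take $p\le q$. Over a general $R$, topological terms are meant in the semialgebraic sense.

### 2.3 Forms over the function field of the pencil

A nondegenerate form over $R(t)$ has an *index function*, namely its index at $t=\lambda\in R$. This is a step function, and we ignore its values at finitely many points. We write $\langle c_1,\dots,c_k\rangle$ for a diagonal form and $m\times\varphi$ for the orthogonal sum of $m$ copies of $\varphi$.

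**Theorem 2** (Witt [Wi]; see [ELP] for general $R$). *A nondegenerate form of rank at least 3 over $R(t)$ is isotropic if it is indefinite at all but finitely many $\lambda\in R$.*

If the height is at least 2, two applications of Theorem 2 show that $tA-B$ has a totally isotropic plane. By Amer's theorem [Am], this is equivalent to $X$ containing a line over $R$. Projection from the line makes $X$ rational [CSS, Proposition 2.2]. Conversely, a line forces the height to be at least 2.

The next reduction is also known [CSS, Theorem 3.2]. Here $X$ may be singular.

**Proposition 2.** *Let $X$ be a geometrically integral complete intersection of two quadrics with $f\not\equiv0$ and a smooth point $o\in X(R)$. Write $tA-B\cong\langle1,-1\rangle\perp\varphi$. Then $R(X)$ is $R$-isomorphic to the function field of the quadric $\varphi=0$ over $R(t)$.*

**Proof.** The quadric $\varphi=0$ parameterizes the lines through $o$ on $tA-B=0$. A general such line meets $X$ in exactly one further point. Conversely, for general $x\in X$ the line $ox$ lies on exactly one member of the pencil, given in terms of the polar forms by $t=B(o,x)/A(o,x)$. ∎

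We call $\varphi$ the *reduced form*. It has rank $d+1$, and its index function is that of the pencil minus one.

### 2.4 Decomposition of the diagonal

If $X$ is stably rational, or only retract rational, then

$$\Delta_X=X\times z+Z\quad\text{in }CH_d(X\times X), \tag{2}$$

where $z$ is a zero-cycle and no component of $Z$ dominates the first factor [CP]. All cycles here are defined over $R$. Our negative results exclude (2).

### 2.5 List of cases

Let $v_2$ denote the 2-adic valuation.

**Table 1.** Classification for $d\ge5$. In Cases 5 and 7–9 we assume $1\le p\le q$.

| Case | Sequence | $d$ | Conclusion |
|---|---|---|---|
| 1 | height 0 | any | no real point, not stably rational |
| 2 | height $\ge2$ | any | contains a line, rational |
| 3 | type $(0,d)$ | any | disconnected, not stably rational |
| 4 | type S | odd | general real $X$ not stably rational |
| 5 | type $(p,q)$ | odd | general real $X$ not stably rational |
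| 6 | type S | even | rational |
| 7 | type $(p,q)$, $v_2(p)=v_2(q)$ | even | rational |
| 8 | type $(p,2^n)$, $p<2^n$ | even | some $X$ over Puiseux series not stably rational |
| 9 | other types $(p,q)$ | even | not decided here |

Cases 1–3 are classical.

## 3 Classification in odd dimension

In this section $R=\mathbb R$ and $d=2g-1$.

**Theorem 3** (Cases 4 and 5, Table 1). *Let $d\ge5$ be odd and let $X$ be general of height 1. Then $X$ has no decomposition (2). In particular, it is neither stably rational nor retract rational.*

### 3.1 Equivariant cohomology

Let $G=\{1,\sigma\}$ be the Galois group of $\mathbb C/\mathbb R$. For a smooth projective real variety $V$, write $H^*(V)=H^*(V(\mathbb C),\mathbb F_2)$, and write $H_G^*(V)$ for Borel equivariant cohomology with the same coefficients. There is a spectral sequence

$$E_2^{a,b}=H^a(G,H^b(V))\Longrightarrow H_G^{a+b}(V) \tag{3}$$

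of modules over $H^*(G,\mathbb F_2)=\mathbb F_2[\omega]$. The localization theorem [AP] gives

$$H_G^*(V)[\omega^{-1}]\cong H^*(V(\mathbb R),\mathbb F_2)\otimes\mathbb F_2[\omega^{\pm1}]. \tag{4}$$

Pullbacks, proper pushforwards and products with classes of real algebraic cycles all come from morphisms between the complexes $R\Gamma(V_{\mathbb C},\mathbb F_2)$ in the derived category of $G$-modules. Hence real correspondences commute with $\sigma$ and act on (3).

Call a class in $H^b(V)$ *liftable* if it comes from $H^b_G(V)$, that is, if it lies in $E_\infty^{0,b}$. Classes of real cycles are liftable. Products of liftable classes are liftable, and so are their images under real correspondences.

**Proposition 3.** *(a) For every $\beta\in H^b(V)$, the class $\beta\cdot\sigma\beta$ is liftable.*

*(b) If $V(\mathbb R)=\emptyset$, then $\int_V\gamma=0$ for every liftable class $\gamma$ of top degree.*

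**Proof.** (a) Steenrod's external square lifts $\beta\times\beta$ to the equivariant cohomology of $V(\mathbb C)^2$, with $G$ exchanging the factors. Pull it back along the equivariant map $x\mapsto(x,\bar x)$.

(b) The action is free, so $\gamma$ is pulled back along the double covering of closed manifolds $V(\mathbb C)\to V(\mathbb C)/G$. Its integral is therefore zero modulo 2. ∎

### 3.2 Consequences of the index sequence

We use the following facts [Re, Do].

- The integral cohomology of $X(\mathbb C)$ is torsion free.
- It has rank one in each even degree from 0 to $2d$, and vanishes in odd degrees other than $d$.
- The hyperplane class $h$ generates it in degree 2, and the class $\ell$ of a line generates it in degree $2d-2$.
- Up to a Tate twist, $H^d(X(\mathbb C),\mathbb Z)$ is isomorphic as a Hodge structure to $H^1(C(\mathbb C),\mathbb Z)$, where $C$ is the genus $g$ curve $y^2=f(\lambda)$.

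From now on $X$ is general of height 1. Every Hodge endomorphism of the middle cohomology is then multiplication by an integer.

The complex conjugations of $X$ and of $C$ both reverse the Hodge decomposition. Under the isomorphism above they therefore differ by a Hodge automorphism, which is $\pm1$. So $H^d(X)\cong H^1(C)$ as $G$-modules over $\mathbb F_2$.

The module $H^1(C)$ consists of the even subsets of the roots of $f$, modulo complements. Let $\rho$ be the rank of $1+\sigma$ on $H^d(X)$. If all roots are real, $\sigma$ acts trivially. If $\sigma$ exchanges just two roots, the image of $1+\sigma$ is spanned by that pair. Together with Proposition 1, this gives

$$\rho=0\ \text{ in type }(p,q),\qquad \rho=1\ \text{ in type S},\qquad \dim H^*(X(\mathbb R),\mathbb F_2)=4-2\rho. \tag{5}$$

**Proposition 4.** *A real correspondence $\Gamma\in CH^d(X\times X)$ acts by one and the same scalar on $H^d(X)$ and on all of $H^2(X),H^4(X),\dots,H^{2d-2}(X)$.*

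**Proof.** Invert $\omega$ in (3) and count ranks over $\mathbb F_2[\omega^{\pm1}]$. On the second page there are $2g$ even rows of rank one. The only nonzero odd row is row $d$, of rank $2g-2\rho$. The total rank is $4g-2\rho$. By (4) and (5), the limit has rank $4-2\rho$. So the ranks of all the differentials add up to $2g-2=d-1$.

Since $X$ has a real point, $\mathbb F_2[\omega]$ injects into $H_G^*(X)$ and the class of a point is liftable. Thus rows $0$ and $2d$ take part in no nonzero differential.

There is only one odd row, so every nonzero differential involves one of the remaining $d-1$ even rows. It therefore has rank one, and there are exactly $d-1$ nonzero differentials. A row of rank one takes part in at most one of them. It follows that each of the rows $2,4,\dots,2d-2$ is joined to row $d$ by a nonzero differential.

Since $X$ is general, $\Gamma$ acts on $H^d(X)$ by a scalar. It acts by that scalar on row $d$ of every page. It commutes with the differentials, so it acts by the same scalar on each row joined to row $d$. ∎

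Write $(\alpha,\beta)=\int_X\alpha\beta\in\mathbb F_2$. On $H^d(X)$ this pairing is nondegenerate, alternating and $\sigma$-invariant.

**Proposition 5.** *There are $\alpha,\beta\in H^d(X)$ with $(\alpha,\beta)=1$ such that either both are liftable or $\beta=\sigma\alpha$.*

**Proof.** In type $(p,q)$, the space $E_2^{0,d}=H^d(X)$ has dimension $2g$. Nonzero differentials leaving this position can end only in the $g-1$ rows $2,4,\dots,d-1$, and each target has dimension at most one. So the liftable classes form a subspace of dimension at least $g+1$. Such a subspace is not totally isotropic.

In type S, the bilinear form $(\alpha,(1+\sigma)\beta)$ has rank one by (5). Alternating forms have even rank, so $(\alpha,(1+\sigma)\alpha)=1$ for some $\alpha$. Since $(\alpha,\alpha)=0$, we get $(\alpha,\sigma\alpha)=1$. ∎

### 3.3 Proof of Theorem 3

Suppose that (2) holds, and write $Z=\sum n_iZ_i$ with each $Z_i$ integral over $\mathbb R$. Let $j_i:D_i\to X$ be a resolution of the image of $Z_i$ in the first factor. This image has some codimension $c_i\ge1$. The strict transform of $Z_i$ in $D_i\times X$ is a real correspondence, and it induces maps $\Phi_i:H^k(X)\to H^{k-2c_i}(D_i)$.

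Let (2) act on $h$, from the second factor to the first. The term $X\times z$ acts as zero, so $h=\sum n_i\,j_{i*}\Phi_i(h)$. Only terms with $c_i=1$ contribute, and $H^2(X)=\mathbb F_2h$. Hence for one of these terms, whose subscript we drop,

$$\dim D=d-1,\qquad j_*\Phi(h)=h. \tag{6}$$

The correspondence is a family of one-cycles on $X$ parameterized by $D$, and $\Phi(h)\in H^0(D)$ is their degree modulo 2. By (6) this degree is odd, so $\Phi(h)=1$.

*Step 1: $D$ has no real point.* Since $A$ has index $N-1$, it is positive definite on some hyperplane. The corresponding hyperplane section $X_0$ has no real point. Restricting the correspondence to a real point of $D$ would give a class of odd degree in $CH_1(X)$. Its intersection with $X_0$ would be a real zero-cycle of odd degree on $X_0$, which is impossible.

*Step 2: the intersection form factors through $D$.* By (6) and Proposition 4, applied to $j_*\Phi$, we have $j_*\Phi(\ell)=\ell$. Let $\Phi^t$ be the map induced by the transposed correspondence, and set

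$$\Gamma(\alpha)=\Phi^t\big(j^*h\cdot\Phi(\alpha)\big).$$

This map preserves degrees and is induced by a real correspondence in $CH^d(X\times X)$. It satisfies $(\Gamma\alpha,\beta)=\int_Dj^*h\cdot\Phi(\alpha)\cdot\Phi(\beta)$. Since $\Phi(h)=1$,

$$(\Gamma h,\ell)=\int_Dj^*h\cdot\Phi(\ell)=(h,j_*\Phi(\ell))=(h,\ell)=1.$$

So $\Gamma$ is the identity on $H^2(X)$. By Proposition 4 it is also the identity on $H^d(X)$. Thus

$$(\alpha,\beta)=\int_Dj^*h\cdot\Phi(\alpha)\cdot\Phi(\beta)\qquad\text{for all }\alpha,\beta\in H^d(X). \tag{7}$$

*Step 3: contradiction.* Take $\alpha,\beta$ from Proposition 5. If both are liftable, then so is $\Phi(\alpha)\Phi(\beta)$. If $\beta=\sigma\alpha$, this product equals $\Phi(\alpha)\cdot\sigma\Phi(\alpha)$, which is liftable by Proposition 3(a). The class $j^*h$ is liftable as well. By Step 1 and Proposition 3(b), the right side of (7) is 0. The left side is 1. ∎

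## 4 Classification in even dimension

In this section $R$ is again any real closed field.

### 4.1 Rounding the index function

Let $d$ be even. Every step function $\iota:R\to\{0,\dots,d+1\}$ is the index function of a form of rank $d+1$. Indeed, take $\langle c_1,\dots,c_{d+1}\rangle$, where $c_i$ is a nonzero polynomial that is positive where $\iota\ge i$ and negative elsewhere.

This form is unique up to a scalar. To see this, multiply two such forms by their determinants. Since the rank is odd, the resulting forms $\varphi,\varphi'$ both have determinant 1 modulo squares. Their index functions still agree. By Theorem 2, the anisotropic part of $\varphi\perp-\varphi'$ has rank at most 2. Its rank is even and its discriminant is trivial, so it is zero. Hence $\varphi\cong\varphi'$.

Thus $\iota$ determines a quadric $Q(\iota)$ over $R(t)$.

**Proposition 6.** *Let $s$ be a power of two and let $k\ge2$. The birational type over $R(t)$ of the quadric defined by $\langle c_0\rangle\perp s\times\langle c_1,\dots,c_k\rangle$ does not change when $c_0$ and $c_1$ are exchanged.*

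**Proof.** Let $\psi$ be the sum of $s$ squares. An affine chart of the quadric is $c_0+\sum_{i=1}^kc_i\psi(u_i)=0$. By Pfister's theorem [La, Chapter X], there is an invertible matrix $T(u_1)$ of rational functions with $\psi(T(u_1)u)=\psi(u_1)\psi(u)$. Put

$$u_1'=u_1/\psi(u_1),\qquad u_i'=T(u_1)^{-1}u_i\quad(i\ge2).$$

This substitution is invertible over a dense open subset of the $u_1$-space. The quadric dominates that space because $k\ge2$. Dividing the equation by $\psi(u_1)$ gives $c_1+c_0\psi(u_1')+\sum_{i\ge2}c_i\psi(u_i')=0$. ∎

**Proposition 7.** *Let $s$ be a power of two dividing $d$. If $\lceil\iota/s\rceil=\lceil\iota'/s\rceil$, then $Q(\iota)$ and $Q(\iota')$ are birational over $R(t)$.*

**Proof.** We use induction on $s$. The case $s=1$ is trivial. Let $s\ge2$, and put $k=d/s$ and $J=\lceil\iota/s\rceil$.

At each point, $\lceil 2\iota/s\rceil$ equals $2J-1$ or $2J$. Replace $\iota$ by $s(J-1)+1$ in the first case and by $sJ$ in the second. This preserves $\lceil2\iota/s\rceil$, so by induction it preserves the birational type. The new function has the form $s(J-e)+e$, where $e$ is a step function with

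$$e\in\{0,1\},\qquad 0\le J-e\le k. \tag{8}$$

The inequalities hold because $J=0$ forces $\iota=0$, while $J=k+1$ forces $\iota=d+1$.

Write $Q_e$ for the resulting quadric. It is defined by $\langle c_0\rangle\perp s\times\langle c_1,\dots,c_k\rangle$ whenever $\langle c_0\rangle$ has index function $e$ and $\langle c_0,\dots,c_k\rangle$ has index function $J$. The same reduction applies to $\iota'$. So it remains to compare $Q_e$ and $Q_{e'}$ for two functions satisfying (8).

If $k=1$, the form is a scalar multiple of $\langle c_0c_1\rangle\perp s\times\langle1\rangle$. The product $c_0c_1$ is negative exactly where $J=1$. Hence $Q_e\cong Q_{e'}$.

If $k\ge2$, define $e''=1$ where $J>\max(e,e')$ and $e''=0$ elsewhere. We claim that

$$0\le J-e-e''\le k-1.$$

Where $e''=1$, this follows from the definition and (8). Where $e''=0$, we have $J\le1\le k-1$, and the lower bound is (8).

We may therefore choose $\langle c_0\rangle$, $\langle c_1\rangle$ and $\langle c_2,\dots,c_k\rangle$ with index functions $e$, $e''$ and $J-e-e''$. Proposition 6 shows that $Q_e$ is birational to $Q_{e''}$. By symmetry, so is $Q_{e'}$. ∎

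### 4.2 Type S and types $(p,q)$ with $v_2(p)=v_2(q)$

**Theorem 4** (Cases 6 and 7, Table 1). *Let $d$ be even. If $X$ has type S, or type $(p,q)$ with $p\ge1$ and $v_2(p)=v_2(q)$, then $X$ is rational. Consequently, if $d$ is a power of two, $X$ is rational if and only if $X(R)$ is nonempty and connected.*

**Proof.** Let $\iota$ be the index function of the reduced form. By Proposition 2, $R(X)$ is the function field of $Q(\iota)$.

Suppose first that $\iota$ runs through $0,1,\dots,d+1$ in order, with jumps at $r_0<\dots<r_d$. Then $Q(\iota)$ is given by $\sum(t-r_i)z_i^2=0$. Solving this equation for $t$ shows that its function field is $R(\mathbb P^d)$. This covers type S.

In type $(p,q)$ the successive values of $\iota$ are

$$0,\ 1,\ \dots,\ p+1,\ p,\ p+1,\ \dots,\ d+1.$$

Put $s=2^{v_2(p)+1}$. Since $v_2(p)=v_2(q)$, the number $s$ divides $d=p+q$. It does not divide $p$, so $\lceil p/s\rceil=\lceil(p+1)/s\rceil$. By Proposition 7 we may raise $\iota$ from $p$ to $p+1$ on the interval that follows the downward jump. The new function runs through $0,1,\dots,d+1$ in order, so $X$ is rational.

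Finally, let $d$ be a power of two and let $X(R)$ be nonempty and connected. Then $X$ contains a line, or has type S, or has type $(p,q)$ with $p\ge1$. In the last case $p+q=d$ forces $v_2(p)=v_2(q)$. So $X$ is rational in every case. The converse holds because the number of components of the real locus is a birational invariant of smooth projective varieties. ∎

### 4.3 Types $(p,2^n)$ with $p<2^n$

The next theorem holds for both parities of $d$. It is proved in the appendix.

**Theorem 5** (Case 8, Table 1). *Let $1\le p<q=2^n$. Over the real closed field $\bigcup_m\mathbb R((\varepsilon^{1/m}))$ there is a smooth $X$ of type $(p,q)$ that has no decomposition (2).*

The real locus $S^p\times S^q$ of this $X$ is connected. Every $d$ that is not a power of two can be written as $p+2^n$ with $1\le p<2^n$.

## 5 Classification by signature sequences

Given $A$ and $B$ over $\mathbb Q$, isolate the real roots of $f$ and compute the index at one rational point of each complementary interval. As in [TWMW], this needs only rational arithmetic. The resulting sequence determines the row of Table 1.

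In Cases 4 and 5 one must also check that $X$ is general. Zarhin [Za] proved that if a polynomial $f$ of degree $N\ge5$ over a field of characteristic zero has Galois group $S_N$, then the Jacobian of $y^2=f(\lambda)$ has geometric endomorphism ring $\mathbb Z$.

**Example 1.** The Laguerre polynomial of degree $N$ has $N$ real roots and Galois group $S_N$ over $\mathbb Q$ [Su]. Let $\theta$ be a root. Choose rational numbers $r<r'$ that enclose the $(p+2)$-th root and no other, and put $\kappa=(\theta-r)(\theta-r')$. On the $\mathbb Q$-vector space $\mathbb Q(\theta)$ define

$$A(z)=\operatorname{Tr}(\kappa z^2),\qquad B(z)=\operatorname{Tr}(\kappa\theta z^2).$$

Over $\mathbb R$ the pencil is $\sum\kappa(\theta_i)(\lambda-\theta_i)z_i^2$, which has type $(p,d-p)$. For odd $d$ it is general by Zarhin's theorem.

For instance, take $N=8$ and $\kappa=(\theta-4)(\theta-5)$. The index sequence is $\langle1|2|3|4|3|4|5|6|7\rangle$. We obtain a fivefold in $\mathbb P^7$, defined over $\mathbb Q$, that has real locus $S^2\times S^3$ and is not stably rational over $\mathbb R$.

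By specialization to this example, $f$ has Galois group $S_N$ over the field generated by the coefficients of $A$ and $B$ whenever these are algebraically independent over $\mathbb Q$. So the pairs that are not general lie in a countable union of proper algebraic subsets. Each type is an open condition on $(A,B)$, so almost every pair of each type is general.

**Example 2.** Let $A=\sum_{i=1}^{11}\epsilon_iz_i^2$ and $B=\sum_{i=1}^{11}i\,\epsilon_iz_i^2$, with $\epsilon_4=-1$ and all other $\epsilon_i=1$. The type is $(2,6)$. This eightfold contains no real line, and it is rational over $\mathbb R$ by Theorem 4.

## 6 Conclusions

Theorems 3–5 and the classical cases of Table 1 combine as follows.

**Theorem 6.** *Let $X$ denote a smooth intersection of two quadrics of dimension $d\ge2$.*

1. *For odd $d\ge5$ and general $X$ over $\mathbb R$, the following are equivalent: $X$ is rational; $X$ is stably rational; $X$ has a decomposition of the diagonal; $X$ contains a real line; every entry of the index sequence lies between $2$ and $d+1$.*
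2. *The statement "$X$ is rational if and only if $X(R)$ is nonempty and connected" holds for all $X$ of dimension $d$ over all real closed fields $R$ if and only if $d$ is a power of two. The same is true with "stably rational" in place of "rational".*

Two questions remain open. In odd dimension we have not treated the special varieties whose Jacobians have extra endomorphisms. In even dimension we have not decided Cases 8 and 9 over $\mathbb R$ itself. The first of these is type $(2,4)$ in dimension 6. In Case 8, Theorem 5 and Tarski's principle show that birational parameterizations and their inverses, if they always exist over $\mathbb R$, cannot have bounded degree.

## Appendix: Proof of Theorem 5

In (1) take

$$a_i=-i\varepsilon\ \ (0\le i\le p),\qquad c=1,\qquad b_0=2,\qquad b_j=3+j\varepsilon\ \ (1\le j\le q).$$

The roots are distinct, so $X$ is smooth of type $(p,q)$.

We use Galois cohomology with coefficients in $\mathbb F_2$. By the Milnor conjecture [Vo, OVV], a symbol $(u_1)\cdots(u_m)$ vanishes exactly when the Pfister form $\bigotimes\langle1,-u_i\rangle$ is isotropic, or equivalently hyperbolic. In particular, the $n$-fold symbol $(-1)^n$ vanishes over any field where the sum of $q$ squares is isotropic.

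*Step 1: the special fibre.* Setting $\varepsilon=0$ gives a real complete intersection $Y$ with pencil

$$t\sum_{i=0}^px_i^2-(t-1)w^2+(t-2)y_0^2+(t-3)\sum_{j=1}^qy_j^2.$$

The singular points of $Y$ are its points in the kernel of some member of the pencil. They form two quadrics, $\sum_{i=0}^px_i^2=0$ and $\sum_{j=1}^qy_j^2=0$, in the corresponding coordinate subspaces. These have codimension at least 3 in $Y$, so $Y$ is normal and geometrically integral. Since $p+1\le q$, the sum of $q$ squares is isotropic over the residue field of every singular point.

The point with $x_0=y_0=1$, $w=\sqrt2$ and all other coordinates zero is a smooth real point of $Y$. It is an isotropic vector of the subform $\langle t,1-t,t-2\rangle$. By Proposition 2, $K=\mathbb R(Y)$ is the function field over $\mathbb R(t)$ of the quadric defined by

$$\varphi_0=p\times\langle t\rangle\perp\langle t(t-1)(t-2)\rangle\perp q\times\langle t-3\rangle.$$

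Put $\xi=(-1)^n\cdot(t(3-t))\in H^{n+1}(K,\mathbb F_2)$.

*Step 2: $\xi$ is unramified over $\mathbb R$.* Let $\nu$ be a discrete valuation of $K$ that is trivial on $\mathbb R$. The residue of $\xi$ is $\nu(t(3-t))$ times the symbol $(-1)^n$. So we may assume that $\nu(t(3-t))$ is odd.

Then $t$ reduces to $0$ or $3$. In both cases $(t-1)(t-2)$ reduces to 2, so it is a square in the completion. There the equation $\varphi_0=0$ takes the form $t\Sigma_1=(3-t)\Sigma_2$, where $\Sigma_1$ and $\Sigma_2$ are nonzero sums of at most $q$ squares. One of the two has odd valuation. Hence the sum of $q$ squares is isotropic over the residue field, and the residue of $\xi$ vanishes.

*Step 3: $\xi$ does not come from $H^{n+1}(\mathbb R,\mathbb F_2)$.* For $1<t<2$, the form $\varphi_0$ has $p$ positive and $q+1$ negative entries. So $K$ has an ordering in which $1<t<2$. Over its real closure $\xi$ vanishes and $(-1)^{n+1}$ does not. Thus $\xi\ne(-1)^{n+1}$.

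Suppose that $\xi=0$. The Pfister form $\pi=q\times\langle1,-t(3-t)\rangle$ is then hyperbolic over $K$. It is anisotropic over $\mathbb R(t)$, being definite for $t<0$. By the Cassels–Pfister subform theorem [La, Chapter X], a scalar multiple of $\varphi_0$ is a subform of $\pi$. But for $1<t<2$ the form $\pi$ has signature $(q,q)$, so it has no definite subform of rank $q+1$. This is a contradiction.

*Step 4: specialization.* Suppose that $X$ has a decomposition (2). It is defined over some $\mathbb R((\varepsilon^{1/m}))$. Specializing as in [CP], we find that the generic point of $Y$ is equal in $CH_0(Y_K)$ to a zero-cycle defined over $\mathbb R$.

Let $\widetilde Y\to Y$ be a resolution that is an isomorphism over the smooth locus, and let $\delta$ be the generic point of $\widetilde Y$. The localization sequence for Chow groups gives

$$\delta=z_K+z'\quad\text{in }CH_0(\widetilde Y_K), \tag{9}$$

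where $z$ is defined over $\mathbb R$ and $z'$ is supported over the singular locus of $Y$.

Evaluation of $\xi$ at closed points, followed by corestriction, defines a homomorphism $CH_0(\widetilde Y_K)\to H^{n+1}(K,\mathbb F_2)$ [Me]. It sends $\delta$ to $\xi$, and it sends $z_K$ to a class that comes from $\mathbb R$.

Let $P$ be a point in the support of $z'$. Blowing up $P$ gives a discrete valuation of $K(\widetilde Y)$ whose residue field is purely transcendental over that of $P$. By Step 1 and Hensel's lemma, the sum of $q$ squares is isotropic over the completion. So $\xi$ vanishes over the completion, and its value in the residue field is zero. Galois cohomology injects under purely transcendental extensions, so $\xi(P)=0$.

Now (9) shows that $\xi$ comes from $\mathbb R$, contrary to Step 3. ∎
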